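\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\s{\mathbf{s}}
\def\bL{\mathbf{L}}
\def\bs{\backslash}
\def\ve{\varepsilon}
\def\ol{\overline}
\def\diag{\operatorname{diag}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title[The GUE law for Hecke--Maass $L$-functions]
{The GUE law for the high zeros of almost all Hecke--Maass $L$-functions of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

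\begin{document}
\begin{abstract}
Assume the generalized Riemann hypothesis. Fix $k$, an arbitrarily large $\theta$, and $A\ge 28(k+1)$, and let $n$ be sufficiently large. We prove that for almost every Hecke--Maass cusp form for $GL_n(\Z)$ with spectral parameter at most $T$, the zeros of its $L$-function at height $T^A$ have the $k$-level correlation of the Gaussian unitary ensemble, for test functions with Fourier support in $[-\theta,\theta]^{k-1}$. The theorem of Rudnick and Sarnak allows support of size $1/n$. The main tool is a Sato--Tate mean value theorem for Hecke polynomials whose length is an arbitrary power of the conductor. Applications include Montgomery's pair correlation law, simplicity of zeros and Gaudin's gap distribution, each to any prescribed accuracy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Most of what is known about zeros in families of $L$-functions of higher degree comes from equidistribution theorems for Hecke eigenvalues. Such theorems were proved by Shin and Templier \cite{ST} for discrete series packets, by Kim, Wakatsuki and Yamauchi \cite{KWY} for holomorphic Siegel cusp forms for $GSp_4$, and by Matz and Templier \cite{MT} for Hecke--Maass forms for $GL_n$. Each of them confirms the random matrix predictions of Katz and Sarnak \cite{KS} for test functions of small Fourier support. To reach support $\theta$ one must average Hecke operators as large as the $\theta$-th power of the conductor, and the error terms allow this only for small $\theta$.

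The same restriction appears in the oldest problem of the subject. Montgomery \cite{Mo} conjectured that the high zeros of $\zeta(s)$ are spaced like the eigenvalues of the Gaussian unitary ensemble (GUE). Under the Riemann hypothesis he proved the pair correlation law for support in $(-1,1)$. Rudnick and Sarnak \cite{RS} treated all correlations for a cuspidal $L$-function of degree $n$, under a mild hypothesis on its coefficients. For pairs their range is $(-1/n,1/n)$. Correlations with bounded support do not determine the local statistics, for instance the distribution of gaps.

Averaging over a family has enlarged the range by bounded factors. Under GRH, the pair correlation of Dirichlet $L$-functions is known on average for support in $(-2,2)$ \cite{CLLR}, and their $k$-level densities for total support less than $4$ \cite{CL}. For one-level densities of newforms averaged over the level, the ranges are $(-4,4)$ \cite{BCL} and, with the sign fixed, $(-3,3)$ \cite{CLM}. On $GL_n$, Blomer's large sieve \cite{Bl} reaches the first power of the level. Arbitrarily large support is available over function fields with a large constant field \cite{KS,Wa}.

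In this paper we obtain any prescribed support for the high zeros of almost every individual $L$-function of level one over $\Q$, once the degree is large.

Let $\cF_n(T)$ be the set of cuspidal automorphic representations $\pi$ of $PGL_n(\A_\Q)$ which are spherical at every place and satisfy $\|\nu_\pi\|\le T$, where $L(s,\pi_\infty)=\prod_i\Gamma_\R(s+\nu_{\pi,i})$. These are the Hecke--Maass cusp forms for $GL_n(\Z)$. By \emph{GRH} we mean the Riemann hypothesis for the standard $L$-functions of all unitary cuspidal representations of $GL_m/\Q$ with $m\le n$, and for $L(s,\pi\times\tilde\pi)$ with $\pi\in\cF_n(T)$. The Rankin--Selberg case is used only in the appendix.

Write the zeros of $L(s,\pi)$, with multiplicity, as $\frac12+i\gamma_j$, and put $\tilde\gamma=\frac n{2\pi}\gamma\log\frac{\gamma}{2\pi e}$. Let $N_\pi(H)$ be the number of $\gamma_j$ in $(H,2H]$. For a function $f$ on $\R^{k-1}$ define
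$$R_k(\pi;f,H)=\frac1{N_\pi(H)}\sum_{\substack{j_1,\dots,j_k\ {\rm distinct}\\ \gamma_{j_1},\dots,\gamma_{j_k}\in(H,2H]}}f(\tilde\gamma_{j_2}-\tilde\gamma_{j_1},\dots,\tilde\gamma_{j_k}-\tilde\gamma_{j_1}).$$
The GUE prediction for this sum is
$$R_k^{\rm GUE}(f)=\int_{\R^{k-1}}f(x_2,\dots,x_k)\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)_{1\le i,j\le k}dx_2\cdots dx_k,\qquad x_1=0.$$

\begin{thm}\label{main}
Let $k\ge2$, $\theta\ge1$ and $A\ge28(k+1)$. There is $n_0=n_0(k,\theta,A)$ with the following property. Fix $n\ge n_0$ and assume GRH. Let $f$ be a Schwartz function on $\R^{k-1}$ whose Fourier transform is supported in $[-\theta,\theta]^{k-1}$. Then for every $\eta>0$,
$$\lim_{T\to\infty}\frac{\#\{\pi\in\cF_n(T):\ |R_k(\pi;f,H)-R_k^{\rm GUE}(f)|>\eta\}}{\#\cF_n(T)}=0,$$
uniformly for $T^{28(k+1)}\le H\le T^A$.
\end{thm}

The degree is fixed in this limit, and the forms are counted without weights. Since $A$ is arbitrary, the spectral parameter may be any small power of the height. As in Montgomery's setting, it is the height that makes the conductor large.

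We say that a property holds for \emph{almost all} $\pi$ if it holds for a proportion $1-o(1)$ of $\cF_n(T)$ as $T\to\infty$.

\begin{cor}\label{cor}
Assume GRH, let $\eta>0$, and put $H=T^A$.
\begin{enumerate}
\item (Pair correlation) Let $A\ge84$ and $a\le b$. If $n$ is sufficiently large, then for almost all $\pi$,
$$\Big|R_2(\pi;1_{[a,b]},H)-\int_a^b\Big(1-\Big(\frac{\sin\pi x}{\pi x}\Big)^2\Big)dx\Big|<\eta,$$
and at least $(1-\eta)N_\pi(H)$ of the zeros with ordinate in $(H,2H]$ are simple.
\item (Gaps) Let $A\ge A_0(\eta)$. If $n$ is sufficiently large, then for almost all $\pi$ the distribution function of the consecutive gaps $\tilde\gamma_{j+1}-\tilde\gamma_j$, $\gamma_j\in(H,2H]$, is everywhere within $\eta$ of Gaudin's GUE gap distribution.
\end{enumerate}
\end{cor}

\begin{remark}
Theorem \ref{main} does not prove the GUE conjecture for any specified $L$-function, and $n_0$ grows with $\theta$. It also does not cover heights below $T^{28(k+1)}$, so it gives nothing at the central point.
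\end{remark}

We now describe the proof. The mean square of a Hecke polynomial over the family is the norm of a Poincar\'e series. We view this series as a sum over the vectors $w$ of a lattice $\Lambda\subset\R^n$, so that off-diagonal terms arise only when $\Lambda$ has an additional short vector. Three observations control them.

First, the dual lattice has vectors whose length is about the $n$-th root of the length of the polynomial. They give transvections close to the identity, and these make the summand nearly periodic along all short vectors of $\Lambda$. Mass on lattices with short vectors therefore makes certain auxiliary Poincar\'e series large. Under GRH such series can be large only through Eisenstein series whose $L$-functions have poles.

Second, the spectral mass of the Eisenstein series with $J$ poles at height about $H$ is at most about $H^{-nJ}$. We prove this by induction on $J$, with a Hankel determinant as amplifier.

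Third, the functional equation rewrites every statistic of the zeros in terms of polynomials whose square gains at most $H^{(1-\ve)n}$ from each pole. We call these polynomials narrow.

Several ingredients are borrowed. The orthogonality on the mirabolic quotient is the Fourier expansion of Piatetski-Shapiro and Shalika \cite{Sha}. Averaging over $GL_n$ families through inner products of Poincar\'e series follows \cite{GK,Bl}. The route from ratios of $L$-functions to correlations is that of Conrey, Farmer and Zirnbauer \cite{CFZ} and Conrey and Snaith \cite{CS}. The use of Schur functions with a bounded number of rows goes back to Bump and Gamburd \cite{BG}, and it appears over function fields in work of Rodgers \cite{Ro}.

Sections \ref{s2} and \ref{s3} introduce the Poincar\'e series and their spectral measures. Section \ref{s4} treats short vectors and Section \ref{s5} treats poles. The mean value theorem is proved in Section \ref{s6}, and Section \ref{s7} deduces a smoothed form of the ratios conjecture. Theorem \ref{main} and Corollary \ref{cor} are proved in Sections \ref{s8} and \ref{s9}. The appendix removes the harmonic weights.

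\section{Preliminaries for Poincar\'e series}\label{s2}

\subsection{Conventions}
We fix $k,\theta,A$ and let $T\to\infty$ with $T^8\le H\le T^A$. The dependence of exponents on $n$ is essential, so we use the following rule. \emph{Constants in expressions such as $H^{O(1)}$, $H^{O(\sqrt n)}$, $H^{O(n)}$, and in bounds $O(1)$ for numbers of variables and sizes of supports, are independent of $n$.} We take $n$ large in terms of them. Constants in $O_n(1)$ and all multiplicative constants may depend on $n$ and on the test functions. A quantity is $H^{o(1)}$ if it is $\ll H^\eta$ for all $\eta>0$, and \emph{negligible} if it is $\ll H^{-B}$ for all $B$.

Vectors are rows, and $e_1,\dots,e_n$ is the standard basis. Let $N=N_n$ be the upper unipotent subgroup of $GL_n$, let $\psi$ be its standard generic character, and let $P=P_n$ be the stabilizer of $e_n$. Put $\delta(\diag(b))=\prod_{i<j}|b_i/b_j|$ and $e(x)=e^{2\pi ix}$. The group $GL_n(\widehat\Z)$ and the adelic quotients of unipotent groups have volume one.

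\subsection{Lattices}
To $g\in GL_n(\A)$ we attach
$$\Lambda_g=\{xg_\infty:\ x\in\Q^n,\ xg_f\in\widehat\Z^n\},\qquad w_g=e_ng_\infty.$$
A function on $P(\Q)\bs GL_n(\A)/GL_n(\widehat\Z)$ is then a function of a lattice $\Lambda$ and a vector $0\ne w\in\Q\Lambda$. An unmarked integral of such a function is over $P(\Q)\bs GL_n(\A)$, that is, it is $\int d\Lambda\sum_w$.

If $g$ has diagonal Iwasawa component $b$, then $\Lambda_g$ has a flag of primitive sublattices, beginning with $\Lambda_g\cap\Q w_g$, whose Gram--Schmidt lengths are $|b_n|_\A,\dots,|b_1|_\A$.

Put $\cN_a(\Lambda)=\#\{u\in\Lambda:|u|\le a\}$. In terms of the successive minima $\mu_i$ we have $\cN_a\asymp\prod_i\max(1,a/\mu_i)$. Hence $\cN_{2a}\ll\cN_a$, and
\begin{equation}\label{short}
\cN_a-1\ll (a/a')\,\cN_{a'}\qquad(a\le a').
\end{equation}

\subsection{Hecke polynomials}
A \emph{shape} is a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$ of positive integers with $\lambda_{i+1}\mid\lambda_i$. Put $|\lambda|=\prod\lambda_i$. Let $\s_\lambda$ be the product over $p$ of the Schur polynomials of weight $(v_p(\lambda_i))_i$ in the $n$ Satake variables at $p$.

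A \emph{polynomial of length at most $Q$} is a linear combination $\cA$ of the $\s_\lambda$ with $|\lambda|\le Q$. We always assume that $Q\le H^{O(n)}$ and that the coefficients are $\ll H^{O_n(1)}$. Its value at the Satake parameters of $\pi$ is $\cA(\pi)$. The $\s_\lambda$ are orthonormal for Haar measure on $\prod_pU(n)$. We write $\langle\ ,\ \rangle_{\rm ST}$ for the Sato--Tate inner product, given by Haar measure on $\prod_pSU(n)$.

Put $\mathbf a(m)=\s_{(m,1,\dots,1)}$, $\bL(s)=\sum\mathbf a(m)m^{-s}$ and $\bL(s)^{-1}=\sum\mathbf b(m)m^{-s}$. A superscript $(r)$ means that the Euler factors at $p\mid r$ are omitted. For each $r$ there is a unique expansion
\begin{equation}\label{exp}
\cA=\sum_{\lambda\mid r^\infty}\s_\lambda\,\cA_{r,\lambda},
\end{equation}
where $\lambda$ involves only primes dividing $r$ and $\cA_{r,\lambda}$ involves none of them. If $r\le H^{O(1)}$, it has $H^{o(1)}$ terms, by Rankin's trick.

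Polynomials act by right convolution through the Satake isomorphism. We normalize the action by
$$(\mathbf a(m)G)(\Lambda,w)=m^{-(n-1)/2}\sum_{[\Lambda:\Lambda']=m}G(\Lambda',w).$$
Then $\s_\lambda$ is a weighted sum over sublattices of index $|\lambda|$. Let $W_\lambda^f$ be the left $\psi$-equivariant, right $GL_n(\widehat\Z)$-invariant function supported on $N(\A_f)\diag(\lambda)GL_n(\widehat\Z)$ which agrees with $\delta^{1/2}$ at $\diag(\lambda)\in GL_n(\A_f)$. Shintani's formula \cite{Shi} is equivalent to $\s_\lambda W^f_1=W^f_\lambda$. The $W^f_\lambda$ are orthonormal on $N(\A_f)\bs GL_n(\A_f)$.

\subsection{Poincar\'e series on the mirabolic quotient}
Put $a_T=\diag(T^{n-1},\dots,T,1)$. A family of smooth functions $W$ on $GL_n(\R)$, depending on $T$ and possibly on other parameters, is \emph{admissible} if
\begin{enumerate}
\item $W(ug)=\psi(u)W(g)$ for $u\in N(\R)$,
\item $W$ is supported in $N(\R)a_T\Omega$ for a fixed compact set $\Omega$,
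\item $DW\ll_DT^{\deg D}\delta(a_T)^{1/2}$ for every left invariant differential operator $D$.
\end{enumerate}
In that case $\|W\|\ll1$ on $N(\R)\bs GL_n(\R)$, and $T^{-\deg D}DW$ is again admissible. All estimates will be uniform in an admissible family. Define
$$G_{\cA,W}(g)=\sum_{\gamma\in N(\Q)\bs P(\Q)}(W\otimes\cA W_1^f)(\gamma g).$$

\begin{lem}\label{pars}
Let $1\le n'\le n$, and let $V$ be the unipotent radical of type $(n',1,\dots,1)$. Let $\phi$ be a bounded function on $GL_n(\A)$ which is left $P_{n'}(\Q)$-invariant, transforms by $\psi$ under $V(\A)$, and has compact support modulo $P_{n'}(\Q)V(\A)$. Put $G(g)=\sum_{\gamma\in (P_{n'}V)(\Q)\bs P(\Q)}\phi(\gamma g)$. Then
$$\int|G|^2=\int_{P_{n'}(\Q)V(\A)\bs GL_n(\A)}|\phi|^2.$$
If $n'=1$, the constant terms of $G$ along all standard maximal parabolic subgroups vanish.
\end{lem}
\begin{proof}
We obtain $G$ by summing successively over $\gamma\in P_m(\Q)\bs GL_m(\Q)$ for $m=n',\dots,n-1$. Each sum is a Fourier series along column $m+1$, in which $\gamma$ has frequency $e_m\gamma\neq0$. Parseval's identity shows that each step is isometric.

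For the second claim, integrate over the radical of type $(i,n-i)$. Its last column removes all frequencies outside the span of $e_{i+1},\dots,e_{n-1}$. For the remaining frequencies we may take $\gamma\in1_i\times GL_{n-1-i}$, which normalizes the radical. Now use induction on $n$.
\end{proof}

\begin{lem}\label{supp}
If $\cA$ has length at most $Q$ and $G_{\cA,W}(\Lambda,w)\ne0$, then $w\in\Lambda$, $|w|\asymp1$, and $\Lambda$ has a sublattice of index at most $Q$ with successive minima $\asymp1,T,\dots,T^{n-1}$. Moreover $\cN_a(\Lambda)\ll H^{O(\sqrt n)}\cN_{a'}(\Lambda)$ whenever $a$ and $a'$ lie between $H^{-O(1)}$ and $H^{O(1)}$.
\end{lem}
\begin{proof}
For $\cA=1$ the first claim is read off from the Gram--Schmidt lengths. The general case follows because $\cA$ sums over sublattices.

Suppose that $j$ successive minima of $\Lambda$ are at most $a$. Then the sublattice just found contains a lattice of rank $j$ and covolume at most $Qa^j$. So $T^{j(j-1)/2}\ll Qa^j$, which gives $j=O(\sqrt n)$. The second claim follows from the product formula for $\cN_a$.
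\end{proof}

\section{Spectral decomposition and spectral measures}\label{s3}

Let $r\ge1$, $v\in(\Z/r\Z)^n$ and $\xi\in\R^n$. Put $e_\xi(g)=e(\xi\cdot w_g)$ and
$$F_{\cA,W}^{v,\xi}(g)=\sum_{\substack{\gamma\in P(\Q)\bs GL_n(\Q)\\ e_n\gamma g_f\equiv v\ (r)}}(e_\xi G_{\cA,W})(\gamma g).$$
This is a smooth function of compact support on $GL_n(\Q)\bs GL_n(\A)$. With $G=G_{\cA,W}$ and $G(\Lambda,0)=0$, we have
\begin{equation}\label{norm}
\sum_v\|F_{\cA,W}^{v,\xi}\|^2=\int\sum_{u\in\Lambda}G(\Lambda,w+ru)\ol{G(\Lambda,w)}\,e(r\xi\cdot u)\ll\int\cN_1|G|^2.
\end{equation}
The inequality holds because $|w|\ll1$ on the support of $G$.

The inner product of $F^{v,\xi}_{\cA,W}$ with an automorphic form unfolds to an integral against the Whittaker function of that form. Hence only generic representations occur in its spectral expansion. By \cite{MW} these are the isobaric sums of unitary cuspidal representations. We give the label $\pi$ to the component isomorphic to $\tilde\pi$, so that a polynomial prime to $r$ acts on it by its value at $\pi$.

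Let $\sigma_{W,r,\xi}$ be the sum over $v$ of the spectral measures of the $F^{v,\xi}_{1,W}$. It is carried by representations of conductor dividing $r$. Its total mass is $\ll1$, by (\ref{norm}) and Lemmas \ref{pars} and \ref{supp}.

\subsection{The primes dividing the level}
\begin{lem}\label{local}
For $r\le H^{O(1)}$,
$$\sum_v\|F_{\cA,W}^{v,\xi}\|^2\ll H^{o(1)}\max_{r'\mid r}\ \max_{\lambda\mid r^\infty}\ |\lambda|\int|\cA_{r,\lambda}(\pi)|^2\,d\sigma_{W,r',\xi}(\pi).$$
\end{lem}
\begin{proof}
By (\ref{exp}) it suffices to prove the following. The sum over $v$ of the spectral measures of the $F^{v,\xi}_{\s_\lambda,W}$ is at most $H^{o(1)}|\lambda|\,\sigma_{W,r',\xi}$, where $r'=r/(r,\lambda_n)$.

Right translations do not change spectral measures. A central translation replaces $\lambda$ by $\lambda/\lambda_n$ and $r$ by $r'$, so we may assume $\lambda_n=1$. Only primitive $v$ then occur, and translation by $GL_n(\widehat\Z)$ reduces us to $v=e_n$. At a prime $p\mid r$ the local vector is now the restriction of $W^f_\lambda$ to $N\diag(\lambda)K_1$. Here $K_1$ is the stabilizer in $GL_n(\Z_p)$ of $e_n$ modulo $r'\Z_p$.

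By uniqueness of Whittaker models, the spectral density at $\pi$ depends on this local vector only through one factor. That factor is the squared norm of the linear form which the vector defines on the Whittaker model of $\pi_p$, namely
\begin{equation}\label{locfac}
{\rm vol}(K_1)^2\sup_{W'}\frac{\delta(\diag\lambda)^{-1}|W'(\diag\lambda)|^2}{\|W'\|^2},
\end{equation}
where $W'$ runs over the non-zero $K_1$-fixed vectors. By Bernstein \cite{Be}, an invariant norm is given by integration over $N_{n-1}(\Q_p)\bs GL_{n-1}(\Q_p)$. Thus we may take
$$\|W'\|^2=\sum_{\kappa\mid p^\infty,\ \kappa_n=1}|\kappa|^{-1}\delta(\diag\kappa)^{-1}|W'(\diag\kappa)|^2.$$
It follows that the supremum in (\ref{locfac}) is at most the $p$-part of $|\lambda|$.

If $\pi_p$ has a $K_1$-fixed vector, then its newvector is one \cite{JPSS}. For the newvector, $\delta^{-1/2}W'(\diag\kappa)$ is the Schur polynomial in the parameters $\alpha_i$ of $L(s,\pi_p)$ \cite{Shi,Ma}. Hence $W'(1)=1$ and $\|W'\|^2\le\prod_{i,j}(1-\alpha_i\ol\alpha_j/p)^{-1}$. This product is $\ll1$, since $|\alpha_i|\le p^{1/2-1/(n^2+1)}$ \cite{LRS,MS}. So for $\lambda=1$ the supremum is $\gg1$. Multiplying the ratios over $p\mid r$ proves the claim.
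\end{proof}

\subsection{The infinite place}
Let $(\chi_1,\dots,\chi_n)$ be the infinitesimal character of $\pi_\infty$. The poles of $L(s,\pi)$ come from the isobaric summands $|\cdot|^{iy}$. Each pole therefore accounts for one $\chi_i$, whose absolute value is the height of the pole.

\begin{lem}\label{freq}
Outside a set of negligible $\sigma_{W,r,\xi}$-measure,
\begin{equation}\label{ess}
\prod_{i=1}^n\max(1,|\chi_i|/T)\ll T+|\xi|.
\end{equation}
\end{lem}
\begin{proof}
Let $E_l(\partial_x)$ be the sum of the principal $l\times l$ minors of the matrix $(\partial/\partial x_{ab})$. The Capelli operator
$$(C_lh)(g)=E_l(\partial_x)\,h(g+gx)\big|_{x=0}$$
is bi-invariant. Its eigenvalue $C_l(\pi)$ is, up to sign, the $l$-th elementary symmetric function of the $\chi_i$ plus a fixed linear combination of the lower ones \cite{HU}.

We have $e_\xi(g+gx)=e_\xi(g)\,e(\sum w_ax_{ab}\xi_b)$ with $w=w_g$. Conjugation by this exponential adds the matrix $2\pi i(w_a\xi_b)$ to $\partial_x$. That matrix has rank one, so it enters each minor at most linearly. Hence
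$$C_l(e_\xi W)=(T+|\xi|)T^{l-1}e_\xi W'$$
with $W'$ admissible, uniformly in $\xi$. Iterating, we find
$$\int|C_l(\pi)|^{2B}d\sigma_{W,r,\xi}\ll_B\big((T+|\xi|)T^{l-1}\big)^{2B}.$$
So $|C_l(\pi)|\le(T+|\xi|)T^l$ for all $l$, outside a negligible set. There the coefficients of $\prod_i(x-\chi_i/T)$ are $\ll T+|\xi|$. The left side of (\ref{ess}) is the Mahler measure of this polynomial, which is at most the sum of the absolute values of its coefficients.
\end{proof}

We write $\int^*$ for integration over the set (\ref{ess}). Since $\cA_{r,\lambda}(\pi)\ll H^{O_n(1)}$ for all $\pi$, the complement contributes negligibly to Lemma \ref{local}.

\section{An estimation of the mass on lattices with short vectors}\label{s4}

The next proposition is a converse to (\ref{norm}). It does not use GRH.

\begin{prop}\label{boot}
Let $\cA$ have length at most $Q$, and put $X=Q^{1/n}T$. Then
$$\int\cN_1|G_{\cA,W}|^2\ll1+H^{O(\sqrt n)}\sup\ |\lambda|\int^*|\cA_{r,\lambda}(\pi)|^2\,d\sigma_{W',r',\xi}(\pi).$$
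The supremum is over $r\le X$, $r'\mid r$, $\lambda\mid r^\infty$, $|\xi|\le XT^3$, and $W'=T^{-\deg D}DW$ with $D$ in a fixed finite set.
\end{prop}
\begin{proof}
Put $G=G_{\cA,W}$ and $R=XT^2$. Fix an even smooth function $\beta\ge0$ supported in the unit ball of $\R^n$, with $\beta(0)=1$ and $\hat\beta\ge0$. Put $Z(\Lambda)=\sum_{u\in\Lambda}\beta(Ru)\asymp\cN_{1/R}(\Lambda)$ and
$$(\mathcal E_rG)(\Lambda,w)=Z(\Lambda)^{-1}\sum_{u\in\Lambda}\beta(Ru)\,G(\Lambda,w+ru).$$

Let $S(g)^2$ be the mean of $\sum_DT^{-2\deg D}|DG(g\tau)|^2$ over $\tau\in GL_n(\R)$ with $\|\tau-1\|\le1/T$. Here $D$ runs over a monomial basis of the operators of degree at most $n^2+1$. Sobolev's inequality at scale $1/T$ gives
\begin{equation}\label{sob}
G(g\tau)-G(g)\ll T^{-1/n}S(g)\qquad\text{if }\|\tau-1\|\ll T^{-1-1/n}.
\end{equation}
We claim that
\begin{equation}\label{point}
|G(g)|\le\max_{r\le X}|\mathcal E_rG(g)|+O(T^{-1/n}S(g)).
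\end{equation}

We may assume $G(g)\ne0$. Let $y_1,\dots,y_n$ realize the successive minima $\mu_1^*\le\dots\le\mu^*_n$ of the dual of $\Lambda=\Lambda_g$. Let $i$ be the first index with $\mu^*_{i+1}>T^{1+1/n}\mu_i^*$, or $i=n$ if there is none. By Minkowski's second theorem and Lemma \ref{supp},
$$(\mu_i^*)^n\,T^{-(1+1/n)n(n-1)/2}\le\prod_a\mu_a^*\ll QT^{-n(n-1)/2}.$$
Hence $\mu_i^*\ll XT^{-1/2}$. There are two cases.

\emph{Case 1: $y(w)\ne0$ for some $y\in\{\pm y_1,\dots,\pm y_i\}$.} Choose the sign so that $r=y(w)$ is a positive integer. Then $r\le X$. If $u\in\Lambda$ and $|u|\le1/R$, the integer $y(u)$ has absolute value less than $1$, so it vanishes. The transvection $\tau:x\mapsto x+y(x)u$ therefore preserves $\Lambda$. It sends $w$ to $w+ru$, and $\|\tau-1\|\le T^{-2}$. Thus $G(\Lambda,w+ru)=G(g\tau)$. Averaging (\ref{sob}) over $u$ gives (\ref{point}).

\emph{Case 2: $w$ lies in the common kernel $\Lambda_0\subset\Lambda$ of $y_1,\dots,y_i$.} Then $i<n$. By Mahler's transference theorem, $\Lambda$ has $n-i$ independent vectors $u_b$ of length $\ll1/\mu^*_{i+1}$. They lie in $\Lambda_0$, because $|y_a(u_b)|<1$ for $a\le i$. The transvections $x\mapsto x+y_a(x)u_b$ with $a\le i$ fix both $\Lambda$ and $w$. They generate a lattice in the unipotent radical of the stabilizer of $\R\Lambda_0$, with a fundamental domain within $O(T^{-1-1/n})$ of the identity. Since $w\in\Lambda_0$, the corresponding rational parabolic subgroup is $P(\Q)$-conjugate to a standard one. By Lemma \ref{pars}, $G(g\tau)$ has mean zero over the fundamental domain. So (\ref{sob}) gives $G(g)\ll T^{-1/n}S(g)$, and (\ref{point}) is proved.

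The operator $\mathcal E_r$ on $\ell^2(\Lambda)$ is convolution with a positive definite probability measure. Hence $0\le\mathcal E_r\le1$ and $\|\mathcal E_rG\|^2\le\langle\mathcal E_rG,G\rangle$. By Fourier inversion and (\ref{norm}),
$$\int Z\,|\mathcal E_rG|^2\le\int\sum_u\beta(Ru)G(\Lambda,w+ru)\ol{G(\Lambda,w)}=\int_{\R^n}\hat\beta(\xi)\sum_v\|F_{\cA,W}^{v,R\xi/r}\|^2\,d\xi.$$
Call the right side $B_r(W)$, and put $I(W)=\int\cN_{1/R}|G_{\cA,W}|^2$. The weight $\cN_{1/R}$ changes by a bounded factor under $g\mapsto g\tau$ for $\tau$ near $1$. So (\ref{point}) gives
$$I(W)\ll\sum_{r\le X}B_r(W)+T^{-2/n}\sum_DI(T^{-\deg D}DW).$$

For every admissible $W$ we have the trivial bound $I(W)\ll H^{O_n(1)}$, with an exponent independent of $W$. After $O_n(1)$ iterations the last term is therefore $\ll H^{-n}$. In $B_r$ the range $|\xi|>T$ is negligible, and we apply Lemmas \ref{local} and \ref{freq} to the rest. Finally, Lemma \ref{supp} lets us replace $\cN_{1/R}$ by $\cN_1$ at the cost of $H^{O(\sqrt n)}$.
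\end{proof}

\section{The contribution of poles}\label{s5}

From now on we assume GRH. Let $\pi$ be an isobaric sum of unitary cuspidal representations, with conductor and infinitesimal character of size $H^{O(1)}$. For each cuspidal summand $\pi'$ and each $\eta>0$, Littlewood's argument gives
\begin{equation}\label{lind}
L(s,\pi')^{\pm1}\ll(H+|s|)^\eta\qquad(\re s\ge\tfrac12+\eta).
\end{equation}
If $L(s,\pi')$ has a pole $\rho$, it is to be multiplied here by $(s-\rho)/(s-\rho+2)$. The argument applies the Borel--Carath\'eodory and three circles theorems to $\log L$, and does not need the Ramanujan conjecture. The bounds survive the removal of the Euler factors at the primes dividing an integer of size $H^{O(1)}$. By the functional equation and convexity, the upper bound for $L$ holds for $\re s\ge\frac12$.

\subsection{Values of polynomials}
Consider a polynomial of the form
\begin{equation}\label{mellin}
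\cA=\int_{\re s_i=2}\Psi(s)\prod_i\bL^{(r_0)}(s_i)^{\iota_i}\,ds,\qquad \iota_i=\pm1,
\end{equation}
with $O(1)$ variables, $r_0\le H^{O(1)}$, and $\Psi$ entire. Suppose that for $\frac12\le\re s_i\le2$ and all $B$,
\begin{equation}\label{psi}
\Psi(s)\ll_BH^{O(1)}\prod_iM_i^{\re s_i-1/2}\big(1+{\rm dist}(\im s_i,E_i)\big)^{-B},
\end{equation}
where $1\le M_i\le H^{O(n)}$ and $E_i\subset[-H^{O(1)},H^{O(1)}]$. Suppose also that the indices with $\iota_i=1$ are divided into \emph{blocks} $I$ with two properties. On each block, $M_i$ and $E_i$ take constant values $M_I$ and $E_I$. The function $\Psi$ is divisible by the Vandermonde determinant $\Delta((s_i)_{i\in I})$ of each block.

\begin{lem}\label{value}
Let $\pi$ be as above, with conductor dividing $r\le H^{O(1)}$. Let $J_I$ be the number of poles of $L(s,\pi)$, with multiplicity, whose imaginary part is within $T/3$ of $E_I$. Then
$$|\lambda|^{1/2}\,\cA_{r,\lambda}(\pi)\ll H^{O(1)}\prod_IM_I^{J_I/2}.$$
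\end{lem}
\begin{proof}
The polynomial $\cA_{r,\lambda}$ is given by (\ref{mellin}) with $r_0$ replaced by $rr_0$ and $\Psi$ by $c_\lambda\Psi$. Here $c_\lambda(s)$ is the coefficient of $\s_\lambda$ in the product of the newly removed Euler factors. Only terms $\prod m_i^{-s_i}$ with $\prod m_i=|\lambda|$ contribute to it, so the divisor bound gives
\begin{equation}\label{cl}
c_\lambda(s)\ll H^{o(1)}|\lambda|^{-1/2}\qquad(\re s_i\ge\tfrac12).
\end{equation}

Move all contours to $\re s_i=\frac12+\eta$, with $\eta$ small in terms of $n$. Only the variables in blocks cross poles. Express the residues as integrals over contours of bounded length which stay within $\eta$ of the poles and at distance $\gg1$ from each of them.

For each block choose a number in $[T/4,T/3]$ which differs by at least $1$ from ${\rm dist}(\im\rho,E_I)$ for every pole $\rho$. It separates the poles into near and far ones. By (\ref{psi}), every term containing a residue at a far pole is negligible.

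Let $\Pi$ be the monic polynomial whose roots are the near poles, and let $J\le J_I$ be its degree. The determinant $\Delta(s_1,\dots,s_{J+1})$ lies in the ideal generated by $\Pi(s_1),\dots,\Pi(s_{J+1})$, as one sees by replacing its column $s_i^J$ with $\Pi(s_i)$. Hence a term vanishes if more than $J$ variables of the block are placed at near poles.

In the remaining terms each residue contributes $M_I^{1/2+\eta}$. By (\ref{lind}), (\ref{psi}) and (\ref{cl}), everything else contributes $H^{O(1)}|\lambda|^{-1/2}$.
\end{proof}

\subsection{The mass of the representations with high poles}
For $0<c<1$, let $J_c(\pi)$ be the number of poles of $L(s,\pi)$ with $|\im s|\ge cH$, counted with multiplicity.

\begin{prop}\label{poles}
Put $M=(H/T^7)^n$. Fix $c$, and let $r\le H^{O(1)}$ and $|\xi|\le H^{O(1)}$. Then
$$\int^*M^{J_c(\pi)}\,d\sigma_{W,r,\xi}(\pi)\ll H^{O(\sqrt n)}.$$
\end{prop}
\begin{proof}
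Put $\Xi_j=(H/T)^{j+1}/T$. We prove the bound for $|\xi|\le\Xi_j$ by induction on $j$, for all $c$ and all admissible $W$. Only $O(1)$ steps are needed.

If $|\xi|\le\Xi_j$ and $\pi$ satisfies (\ref{ess}), then $(H/T)^{J_c(\pi)}\ll_c\Xi_j$. So for large $T$ we have $J_c(\pi)\le j$ for every fixed $c$. This settles the case $j=0$. Also, every pole has height $\ll(H/T)^{j+1}$.

Let $j\ge1$. There are at most $n$ poles. So there is $c'$, in a fixed finite subset of $[c/2,c]$, such that no pole has $\big||\im s|-c'H\big|\le cH/(10n)$. Put $J=J_{c'}(\pi)$, so that $J_c(\pi)\le J\le j$. It suffices to treat the $\pi$ with given values of $c'$ and of $J\ge1$.

Let $E=\{y:c'H\le|y|\le H^{j+1}\}$. Fix $\omega_0\in C_c^\infty(-1,1)$ with $\omega_0(0)=1$, and put
$$\omega(s)=\frac1{2\pi}\int_E\int_\R\omega_0(x)e^{(s-1-iy)x}\,dx\,dy.$$
In vertical strips, $\omega(s)$ decays rapidly with the distance from $\im s$ to $E$. Likewise $1-\omega(s)$ decays rapidly with the distance to the complement of $E$. Define
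$$\mathbf h_b=\frac1{2\pi i}\int_{(2)}s^b\omega(s)M^{s-1}\bL^{(r)}(s)\,ds,\qquad \mathcal D=M^{J/2}\det(\mathbf h_{a+b})_{0\le a,b<J}.$$
Then $\mathcal D$ is a polynomial prime to $r$, of length at most $(3M)^J$.

We first bound $\mathcal D(\pi)$ from below. Let $\Pi(s)=\prod(s-\rho)$, the product over the $J$ poles with $\im\rho\in E$, and put $K(s)=\Pi(s)M^{s-1}L^{(r)}(s,\pi)$. Moving the contour to $\re s=\frac34$ gives
$$\mathbf h_b(\pi)=\sum_{\rho:\ \Pi(\rho)=0}\operatorname*{Res}_{s=\rho}\frac{s^bK(s)}{\Pi(s)}+O(M^{-1/4}H^{O(1)}),$$
and the sum of residues is $\ll H^{O(1)}$.

The bilinear form $(h_1,h_2)\mapsto\sum{\rm Res}\,(h_1h_2/\Pi)$ on $\mathbb C[s]/(\Pi)$ has determinant $\pm1$ in the basis $1,s,\dots,s^{J-1}$. Multiplication by $K$ has determinant $\prod K(\rho)$, where the poles are repeated according to multiplicity. So the Hankel determinant of the main terms is $\pm\prod K(\rho)$. By (\ref{lind}) this is $\gg H^{-1}$. Since $M\ge H^{n/8}$ and $n$ is large, the error terms do not matter, and
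\begin{equation}\label{amp}
M^J\ll H^2|\mathcal D(\pi)|^2.
\end{equation}

Next we bound the mean square of $\mathcal D$. Since $\mathcal D$ is prime to $r$, (\ref{norm}) gives
$$\int|\mathcal D|^2d\sigma_{W,r,\xi}\ll\int\cN_1|G_{\mathcal D,W}|^2.$$
We apply Proposition \ref{boot} to the right side. The new frequencies are at most
$$XT^3\ll(H/T^7)^JT^4,$$
so they are less than $\Xi_{J-1}\le\Xi_{j-1}$.

The polynomial $\mathcal D$ has the form (\ref{mellin}) with a single block, and with $\Psi$ a constant multiple of $\Delta(s)^2\prod_i\omega(s_i)M^{s_i-1/2}$. By Lemma \ref{value}, the integrand in Proposition \ref{boot}, including the factor $|\lambda|$, is $\ll H^{O(1)}M^{J_{c/3}(\pi)}$. The induction hypothesis now gives $\int|\mathcal D|^2d\sigma_{W,r,\xi}\ll H^{O(\sqrt n)}$. With (\ref{amp}) this completes the step.
\end{proof}

\section{A mean value theorem for long Hecke polynomials}\label{s6}

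Put $\ve=1/(2k+2)$, and assume from now on that $H\ge T^{14/\ve}=T^{28(k+1)}$. For $t\in[H,2H]$ put $\ell_t=n\log(t/2\pi)$. Define two measures on $\R$, with polynomial coefficients, by
$$\fa_t=\sum_m\frac{\mathbf a(m)}{m^{1/2+it}}\,\delta_{(\log m)/\ell_t},\qquad \fb_t=\sum_m\frac{\mathbf b(m)}{m^{1/2+it}}\,\delta_{(\log m)/\ell_t},$$
where $\delta_x$ is the point mass at $x$. Their Laplace transforms are $\bL(\frac12+it+z/\ell_t)^{\pm1}$. For a test function $\Phi$ we write $\tilde\Phi(z)=\int\Phi(x)e^{z\cdot x}dx$. Thus
\begin{equation}\label{lap}
\langle\fa_t,\Phi\rangle=\frac1{2\pi i}\int\tilde\Phi(z)\,\bL(\tfrac12+it+z/\ell_t)\,dz,
\end{equation}
and similarly for $\fb_t$ and for tensor products.

Let $t_1,t_2\in[H,2H]$ with $|t_1-t_2|\ge T$.

\begin{Def}
A polynomial is narrow at $t$ if it has the form
$$\big\langle\fa_t^{\otimes i}\otimes\fa_t^{\otimes j}\otimes\fb_t^{\otimes l},\ \Delta(\partial_x)\Delta(\partial_y)\Phi(x,y,u)\big\rangle.$$
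Here $i,j,l=O(1)$, the function $\Phi\in C_c^\infty(\R^i\times\R^j\times\R^l)$ is supported in a ball of radius $O(1)$ about $0$, and there is $c\in(0,1-\ve)$ such that all $x_a<c$ and all $y_b<1-\ve-c$ on the support. A polynomial is narrow if it is the product of one that is narrow at $t_1$ and one that is narrow at $t_2$.
\end{Def}

The variables $u$ may range over any fixed bounded set. So a narrow polynomial can be as long as any fixed power of the conductor $H^n$. The estimates below are uniform in $t_1,t_2$ and for $\Phi$ in a bounded subset of $C_c^\infty$.

By (\ref{lap}), a narrow polynomial has the form (\ref{mellin}). At each height $t$ it has two blocks, with $E_I=\{t\}$ and with $M_I=e^{c\ell_t}$ and $e^{(1-\ve-c)\ell_t}$. No pole is within $T/3$ of both heights. Hence, in Lemma \ref{value},
\begin{equation}\label{gain}
\prod_IM_I^{J_I}\le H^{(1-\ve)nJ_{1/2}(\pi)}.
\end{equation}

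\subsection{Passing to a quotient lattice}
Fix a large constant $C$. Let $\cN'(\Lambda,w)$ be the number of $u\in\Lambda$ with $|u|\le C$ which are not proportional to $w$.

\begin{prop}\label{drop}
If $\cA$ is narrow, then
$$\int\cN_1|G_{\cA,W}|^2\ll H^{O(\sqrt n)},\qquad\int\cN'|G_{\cA,W}|^2\ll H^{O(\sqrt n)}\,T^{-\ve n/2}.$$
\end{prop}
\begin{proof}
We apply Sections \ref{s4} and \ref{s5} in rank $n'=n-\lfloor\ve n/2\rfloor$. Note that
\begin{equation}\label{room}
(H/T^7)^{n'}\ge H^{(1-\ve/2)^2n}\ge H^{(1-\ve)n}.
\end{equation}

Sort the shapes occurring in $\cA$ by their entry $q$ in position $n'+1$, and then by their part $\lambda$ at the primes dividing $q$. Thus $\lambda_{n'+1}=q$. Since $q^{n'}$ is at most the length of $\cA$, we have $q\le H^{O(1)}$, and there are $H^{O(1)}$ classes. By Cauchy's inequality it suffices to treat one class.

The part of $\cA$ in this class is $\s_\lambda\cA'$. Here $\cA'$ is obtained from $\cA_{q,\lambda}$ by deleting the shapes with more than $n'$ entries different from $1$. Setting $n-n'$ Satake variables equal to zero performs exactly this deletion, and it takes $\bL$ to the corresponding series in rank $n'$. So $\cA'$, viewed in rank $n'$, has the form (\ref{mellin}) with $r_0=q$ and with $c_\lambda\Psi$ in place of $\Psi$.

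Put $\kappa=(\lambda_1/q,\dots,\lambda_{n'}/q)$ and $m=\prod_{i>n'}\lambda_i$, so that $|\lambda|=|\kappa|q^{n'}m$. Let $\cB=\s_\kappa\cA'$, a polynomial in rank $n'$. We apply Lemma \ref{value} to $|\lambda|^{1/2}\cA'$, using (\ref{cl}) and (\ref{gain}). For the part $\kappa'$ of $\kappa$ prime to $r$ we use $\s_{\kappa'}(\pi)\ll H^{o(1)}|\kappa'|^{1/2}$. For every shape $\lambda'\mid r^\infty$ this gives
$$|\lambda'|\,|\cB_{r,\lambda'}(\pi)|^2\ll H^{O(1)}\,\frac{|\kappa|}{|\lambda|}\,H^{(1-\ve)nJ_{1/2}(\pi)}.$$
Apply Propositions \ref{boot} and \ref{poles} to $(|\lambda|/|\kappa|)^{1/2}\cB$, and use (\ref{room}). For every admissible $W'$ of rank $n'$ we obtain
\begin{equation}\label{lower}
\int\cN_1|G_{\cB,W'}|^2\ll H^{O(\sqrt n)}q^{-n'}m^{-1}.
\end{equation}

We now return to rank $n$. Let $\phi$ be the sum of $W\otimes\s_\lambda\cA'W_1^f$ over $N_{n'}(\Q)\bs P_{n'}(\Q)$. Then $G_{\s_\lambda\cA',W}$ is obtained from $\phi$ as in Lemma \ref{pars}. Write $g=u\diag(h,b)g_0$, with $u\in V(\A)$, $h\in GL_{n'}(\A)$, $b=(b_i)_{i>n'}$, and $g_0\in O(n)GL_n(\widehat\Z)$. The Haar measure is $\delta_V^{-1}du\,dh\,db\,dg_0$, where $\delta_V$ is the modulus of $V$.

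The function $\phi$ vanishes unless $b_{i,f}\in\lambda_i\widehat\Z^\times$ and $|b_{i,\infty}|\asymp T^{n-i}$ for all $i>n'$. Let $z$ be the idele with $z_\infty=T^{n-n'}$ and $z_f=q$. When these conditions hold,
$$\phi(g)=\psi(u)\,\delta_V(\diag(h,b))^{1/2}\,G_{\cB,W'}(z^{-1}h).$$
Here $W'$ depends on $b_\infty$ and $g_0$, and runs over an admissible family of rank $n'$.

Put $\Lambda'=\Lambda_{z^{-1}h}$. The lattice $\Lambda_g$ has a primitive sublattice of rank $n-n'$ with Gram--Schmidt lengths $\asymp T^{n-i}/\lambda_i$, $n'<i\le n$. The quotient is isometric to $(T^{n-n'}/q)\Lambda'$. Each coset of the sublattice has $\ll m$ points in the ball of radius $C$. Since $q\le T^{n-n'}$ for large $n$, it follows that
$$\cN_C(\Lambda_g)\ll m\,\cN_1(\Lambda').$$
Suppose that $q\le T^{1/2}$. Then the Gram--Schmidt lengths with $n'<i<n$ are $\gg T^{1/2}$. So a vector counted by $\cN'$ has non-zero image in the quotient, and (\ref{short}) gives
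$$\cN'(\Lambda_g,w_g)\ll m\,q\,T^{n'-n}\cN_1(\Lambda').$$

Split $\phi$ into $\ll\log H$ pieces according to the dyadic size of $\cN_1(\Lambda')$. Each piece satisfies the hypotheses of Lemma \ref{pars}. The functions $\cN_C$ and $\cN'$ are left $P(\Q)$-invariant, so the last two bounds hold, with that dyadic size, on the support of the sum formed from the piece.

Lemma \ref{pars} and (\ref{lower}) now give $\int\cN_C|G_{\s_\lambda\cA',W}|^2\ll H^{O(\sqrt n)}q^{-n'}$. This proves the first assertion. It also proves the second when $q>T^{1/2}$, since then $q^{-n'}\le T^{-\ve n/2}$. When $q\le T^{1/2}$, the second assertion follows in the same way from the bound for $\cN'$.
\end{proof}

\subsection{The mean value theorem}
Let $W$ be admissible and right $O(n)$-invariant. Put $W^\circ(g)=\int_0^\infty W(zg)\,dz/z$, and assume that $\|W^\circ\|\asymp1$ on $\R_{>0}N(\R)\bs GL_n(\R)$. Take $r=1$ and $\xi=0$, and put
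$$F^\circ_\cA(g)=\int_0^\infty F_{\cA,W}^{0,0}(zg)\,\frac{dz}z.$$
Let $\sigma_W$ be the spectral measure of $F_1^\circ$ on $\R_{>0}GL_n(\Q)\bs GL_n(\A)$, divided by $2\|W^\circ\|^2$. It is carried by generic, everywhere spherical representations with trivial central character, both cuspidal and Eisenstein. Its mass is $\ll1$. The proof of Lemma \ref{freq} shows that $\|\nu_\pi\|\ll T^2$ outside a set of negligible measure.

\begin{thm}\label{mean}
If $\cA$ and $\cB$ are narrow and $n$ is large, then
$$\int\cA(\pi)\ol{\cB(\pi)}\,d\sigma_W(\pi)=\langle\cA,\cB\rangle_{\rm ST}+O(T^{-\ve n/5}).$$
\end{thm}
\begin{proof}
The left side, multiplied by $2\|W^\circ\|^2$, equals
$$\langle F^\circ_\cA,F^\circ_\cB\rangle=\int_0^\infty\int\sum_{w,w'\in\Lambda}G_{\cA,W}(\Lambda,w)\,\ol{G_{\cB,W}(z\Lambda,zw')}\,d\Lambda\,\frac{dz}z.$$

Consider first the terms $w'=aw$ with a given $a\in\Q^\times$. They give the inner product of $G_{\cA,W}$ with the translate of $G_{\cB,W}$ by the central element $za$. By Lemma \ref{pars}, its integral over $z$ is
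$$\|W^\circ\|^2\int_{\prod_pU(n)}\cA\,\ol\cB\,\prod_p{\det}_p^{v_p(a)}.$$
Summing over $a$ restricts the integral to $\prod_pSU(n)$. The two signs of $a$ contribute equally, so we obtain $2\|W^\circ\|^2\langle\cA,\cB\rangle_{\rm ST}$.

Now let $w$ and $w'$ be independent. Comparing covolumes in Lemma \ref{supp} shows that $z^{\pm1}\le H^{O(1)}$. By symmetry we may assume $z\le1$. For given $w'$ there are at most $\cN'(z\Lambda,zw')$ choices of $w$. For given $w$ there are at most $\cN_{C/z}(\Lambda)\ll H^{O(\sqrt n)}\cN_1(\Lambda)$ choices of $w'$. By Cauchy's inequality and Proposition \ref{drop}, these terms contribute
$$\ll H^{O(\sqrt n)}\Big(\int\cN_1|G_{\cA,W}|^2\Big)^{1/2}\Big(\int\cN'|G_{\cB,W}|^2\Big)^{1/2}\ll H^{O(\sqrt n)}T^{-\ve n/4}.$$
Since $H\le T^A$, this is $\ll T^{-\ve n/5}$ for large $n$.
\end{proof}

\section{Ratios of $L$-functions and random matrices}\label{s7}

For a positive integer $\ell$ and $g\in U(\ell)$, write $\det(1-xg)=\sum a_jx^j$ and $\det(1-xg)^{-1}=\sum b_jx^j$. Put
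$$\fa_g=\sum_j a_j\delta_{j/\ell},\qquad\fb_g=\sum_j b_j\delta_{j/\ell}.$$
A \emph{ratio statistic} is an expression
$$\cM=\big\langle(\fa\otimes\fb)^{\otimes k_1}\otimes(\ol\fa\otimes\ol\fb)^{\otimes k_2},\ \Phi\big\rangle,\qquad k_1+k_2\le k,$$
where $\Phi$ is a fixed smooth function supported in a ball of radius $O(1)$ about $0$. We write $\cM(\pi,t)$ for its value on $\fa_t,\fb_t$ at $\pi$, and $\cM(g)$ for its value on $\fa_g,\fb_g$.

Suppose that $\pi$ has level one and $\|\nu_\pi\|\ll T^2$. Then $L(s,\pi)$ has no pole near height $t$, so (\ref{lind}) and (\ref{lap}) give
\begin{equation}\label{ptw}
\cM(\pi,t)=H^{o(1)}.
\end{equation}

\begin{thm}\label{ratio}
For each ratio statistic the limit $\mathbb E\cM=\lim_{\ell\to\infty}\int_{U(\ell)}\cM(g)\,dg$ exists. If $n$ is large in terms of $k$, $A$ and the supports, then
$$\lim_{T\to\infty}\int\cM_1(\pi,t_1)\cM_2(\pi,t_2)\,d\sigma_W(\pi)=\mathbb E\cM_1\cdot\mathbb E\cM_2,$$
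uniformly for $T^{28(k+1)}\le H\le T^A$ and $t_1,t_2\in[H,2H]$ with $|t_1-t_2|\ge T$.
\end{thm}
\begin{proof}
We decompose a ratio statistic into narrow pieces, in the same way for matrices and for $L$-functions. We then check that each piece has the same limiting mean in the two settings.

\emph{Step 1: reflection.} Since $a_{\ell-j}=\det(-g)\ol a_j$, we have
\begin{equation}\label{refl}
\langle\fa,\Phi(x)\rangle=\epsilon\,\langle\ol\fa,\Phi(1-x)\rangle
\end{equation}
for $\fa=\fa_g$ and $\epsilon=\det(-g)$.

Let $\pi$ be in the support of $\sigma_W$, with $\|\nu_\pi\|\ll T^2$. We have $\sum_i\nu_{\pi,i}=0$. For imaginary $z$ with $|z|\le T$, the functional equation and Stirling's formula therefore give
$$L(\tfrac12+it+z/\ell_t,\pi)=\epsilon_t\,e^{-z}\,\ol{L(\tfrac12+it+z/\ell_t,\pi)}\,\big(1+O(T^4/H)\big).$$
The number $\epsilon_t=(\Gamma_\R(\frac12-it)/\Gamma_\R(\frac12+it))^n$ has modulus one and is independent of $\pi$.

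In (\ref{lap}), move the variables of $\fa$ and $\ol\fa$ to the critical line, and the others to distance $\eta$ from it. The residues are negligible. We conclude that (\ref{refl}), with $\epsilon=\epsilon_t$, and its conjugate may be applied to any factor of a tensor product, with an error $O(H^{-1/2})$.

\emph{Step 2: decomposition.} Let $x$ and $x'$ be the variables of the factors $\fa$ and $\ol\fa$. All our measures live on the positive orthant. Near the orthant we can solve $(\partial_i-\partial_j)\Phi_1=\Phi$ with $\Phi_1\in C_c^\infty$. To do so, integrate along the lines in the direction $e_i-e_j$ and cut off away from the orthant. The support is compact because the sum of the coordinates stays bounded. Repeating this, we may assume that
$$\Phi=\Delta(\partial_x)\Delta(\partial_{x'})\Phi_1.$$

Choose $k+1$ disjoint closed intervals of length $\ve$ in $(0,1)$. The coordinates of $x$ and $x'$, at most $k$ in number, always miss one of them. By a partition of unity we may assume that there is an interval $[c,c+\ve]$ such that, on the support of $\Phi_1$, each of these coordinates stays below $c$ or stays above $c+\ve$.

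Apply (\ref{refl}) or its conjugate to each coordinate above $c+\ve$. It becomes a coordinate below $1-\ve-c$ of the conjugate measure. A Vandermonde determinant is divisible by the product of those of two complementary sets of variables, and we absorb the quotient into $\Phi_1$.

Thus $\cM$ is a finite sum of \emph{pieces} $\epsilon^d\langle\,\cdot\,,\Phi_2\rangle$. In a piece, the number of factors $\fa$ minus the number of factors $\fb$ is $-d$, and for the conjugate factors this difference is $d$. On each side, the variables of $\fa$ or $\ol\fa$ form two groups, lying below $c$ and below $1-\ve-c$, and $\Phi_2$ carries the Vandermonde operator of each group. The decomposition depends only on $\Phi$.

Let $z_i$ and $z_j'$ be the Laplace variables of the unconjugated and conjugated factors of a piece. Let $\iota_i$ and $\iota_j'$ be $1$ for $\fa,\ol\fa$ and $-1$ for $\fb,\ol\fb$. If $d=0$, put
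\begin{equation}\label{Q}
\mathcal Q(\Phi_2)=\int_{\re z_i=\re z'_j=1}\tilde\Phi_2(z,z')\prod_{i,j}(z_i+z_j')^{-\iota_i\iota_j'}\prod_i\frac{dz_i}{2\pi i}\prod_j\frac{dz'_j}{2\pi i}.
\end{equation}
If $d\ne0$, put $\mathcal Q(\Phi_2)=0$.

\emph{Step 3: the mean of a piece over $U(\ell)$ tends to $\mathcal Q(\Phi_2)$.} Regard $(-1)^ja_j$ and $b_j$ as the elementary and complete symmetric functions. The Hall inner product is the one which makes all Schur functions orthonormal.

Let $\nabla_i$ be the forward difference quotient with step $1/\ell$. As a formal power series in $1/\ell$, the operator $\nabla_i-\nabla_j$ is $\partial_i-\partial_j$ times a unit. So we may replace each $\Delta(\partial)$ by $\Delta(\nabla)$, acting on a function with the same support, at the cost of changing $\Phi_2$ by $O(\ell^{-B})$ for any $B$. This is harmless. Indeed, a product of boundedly many $a_j$ and $b_j$ with $j\ll\ell$ has Hall norm $\ell^{O(1)}$, and the Hall norm dominates the norm in $L^2(U(\ell))$.

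After summation by parts, each group of variables gives a linear combination of determinants $\det(a_{m_i-j+1})_{i,j}$. By the Jacobi--Trudi identity, such a determinant is zero or, up to sign, a Schur function with at most $\max m_i$ rows. Row numbers are subadditive under products, and each $b_j$ has at most one row. Hence both sides of the piece involve only Schur functions with at most $(1-\ve)\ell+O(1)<\ell$ rows.

For two such Schur functions $S$ and $S'$, the mean of $\det^dS\,\ol{S'}$ is $1$ if $d=0$ and $S=S'$, and is $0$ otherwise. So the mean of the piece vanishes for $d\ne0$. For $d=0$ it is given by the Hall inner product. By Cauchy's identity, that is (\ref{Q}) with $z_i+z_j'$ replaced by $\ell(1-e^{-(z_i+z_j')/\ell})$. This quantity is $\gg1$ and $\ll|z_i+z_j'|$, so dominated convergence applies.

\emph{Step 4: the arithmetic mean.} Take a piece at $t_1$ and a piece at $t_2$, with exponents $d_1$ and $d_2$. Expand the test functions, before the Vandermonde operators are applied, in Fourier series times fixed cutoffs. This writes the product of the two pieces as an absolutely convergent combination of terms $\epsilon_{t_1}^{d_1}\epsilon_{t_2}^{d_2}\cA\ol\cB$, with $\cA$ and $\cB$ narrow. By Theorem \ref{mean} we may replace $\sigma_W$ by the Sato--Tate measure.

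Put $s_i=\frac12+it+z_i/\ell_t$ and $s_j'=\frac12-it+z_j'/\ell_t$, where $t$ is the height to which the variable belongs. On $SU(n)$ with $n\ge3$, the functions ${\rm tr}\,g$, $({\rm tr}\,g)^2$ and ${\rm tr}\,g^2$ have mean $0$, and $|{\rm tr}\,g|^2$ has mean $1$. Hence the Sato--Tate mean of $\prod_i\bL(s_i)^{\iota_i}\prod_j\ol\bL(s_j')^{\iota'_j}$ is
$$\mathcal Z(s,s')\prod_{i,j}\zeta(s_i+s_j')^{\iota_i\iota_j'}.$$
Here $\mathcal Z$ is an Euler product whose factors are $1+O(p^{-3/2})$ when all real parts are at least $\frac12$. If $d_1=d_2=0$, every factor equals $1$ at $z=z'=0$, so $\mathcal Z\to1$ for fixed $z,z'$.

The pairs $i,j$ at a common height $t$ contribute $(1+o(1))\,\ell_t^{-d^2}\prod(z_i+z_j')^{-\iota_i\iota_j'}$.

The pairs at different heights involve $\zeta$ within $O(1/\log H)$ of $1\pm i(t_1-t_2)$, with total exponent $-d_1d_2$ for each sign. There $\zeta^{\pm1}$ and $\zeta'/\zeta$ are $O(\log\log H)$, by the Riemann hypothesis. So these pairs contribute $1+o(1)$ if $d_1=d_2=0$, and at most a fixed power of $\log\log H$ in any case.

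Finally, for real $y$ and $\re u\asymp1/\log H$, the Euler product gives
$$\log\zeta(1+iy+u)-\log\zeta(1+iy+1/\log H)\ll\log(2+|u|\log H).$$
Hence the integrand is bounded by the Laplace transforms of the test functions times a fixed polynomial in $|z|$ and $|z'|$. By dominated convergence, the mean tends to the product of the two values of $\mathcal Q$. Summing over the pieces and using Step 3 proves the theorem.
\end{proof}

\section{Proof of the main theorem}\label{s8}

Choose a Schwartz function $f_0$ on $\R$ with $\int f_0=1$ and $\hat f_0$ supported in $[-1,1]$. Put
$$f_1(x_1,\dots,x_k)=f_0(x_1)f(x_2-x_1,\dots,x_k-x_1).$$
Then $\hat f_1$ is supported in a ball whose radius depends only on $k$ and $\theta$. For $\pi\in\cF_n(T)$ and $t\in[H,2H]$, let $x_j=(\gamma_j-t)\ell_t/2\pi$ and
$$Y(\pi,t)=\sum_{j_1,\dots,j_k\ {\rm distinct}}f_1(x_{j_1},\dots,x_{j_k}).$$
Let ${\rm Av}_t$ denote the mean over $[H,2H]$ with respect to $d\tilde t=\ell_t\,dt/2\pi$. For $\gamma_j$ near $t$ we have $x_j=\tilde\gamma_j-\tilde t+O(|\gamma_j-t|^2/H)$. A unit interval contains $O(\log H)$ ordinates, and $N_\pi(H)\sim\int_H^{2H}d\tilde t$. Therefore
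\begin{equation}\label{av}
R_k(\pi;f,H)={\rm Av}_t\,Y(\pi,t)+o(1),
\end{equation}
uniformly in $\pi$.

For $\hat h\in C_c^\infty(\R)$, the explicit formula (see \cite[Chapter 5]{IK}) and Stirling's formula give
\begin{equation}\label{expl}
\sum_jh(x_j)=\hat h(0)-\langle\fa_t\otimes\fb_t,\,x\hat h(x+y)\rangle-\langle\ol\fa_t\otimes\ol\fb_t,\,x\hat h(-x-y)\rangle+O(H^{-1/2}).
\end{equation}
Here we have written $-L'/L$ as the product of $-L'$ and $1/L$. The test functions may be cut off away from the positive quadrant, so both pairings are ratio statistics.

The identity (\ref{expl}) holds without error term for $g\in U(\ell)$, if the $x_j$ are the real zeros of $\det(1-e(-x/\ell)g)$. In that case it is the Poisson summation formula.

By inclusion and exclusion, $Y$ is a linear combination of unrestricted sums of restrictions of $f_1$ to diagonals. Apply (\ref{expl}) in each variable, and use (\ref{ptw}). This gives
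$$Y(\pi,t)=\cM(\pi,t)+o(1),$$
where $\cM$ is a finite sum of ratio statistics depending only on $f_1$. The same $\cM$ satisfies $\cM(g)=\sum_{\rm distinct}f_1(x_{j_1},\dots,x_{j_k})$ for $g\in U(\ell)$. Dyson's formula for the correlations of $U(\ell)$ (see \cite{KS}) therefore gives
$$\mathbb E\cM=R_k^{\rm GUE}(f).$$

We now show that
\begin{equation}\label{var}
\int\big|{\rm Av}_t\,\cM(\pi,t)-\mathbb E\cM\big|^2\,d\sigma_W(\pi)=o(1).
\end{equation}
Expand the square as an average over $t_1$ and $t_2$. The pairs with $|t_1-t_2|\ge T$ contribute $o(1)$, by Theorem \ref{ratio} applied to $\cM-\mathbb E\cM$ and its conjugate. The other pairs contribute $\ll H^{o(1)}T/H$, by (\ref{ptw}).

The integrand in (\ref{var}) is non-negative, so we may discard the Eisenstein spectrum. Let $\eta'>0$, and average (\ref{var}) over the family of vectors $W$ given by Proposition \ref{weights} in the appendix. With (\ref{av}) we obtain
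$$\frac1{\#\cF_n(T)}\sum_{\pi\in\cF^*}\big|R_k(\pi;f,H)-R_k^{\rm GUE}(f)\big|^2=o(1),$$
where $\cF^*$ contains all but a proportion $\eta'$ of $\cF_n(T)$. The required size of $n$ does not depend on the family $W$, so $\eta'$ may be taken arbitrarily small. Theorem \ref{main} follows from Chebyshev's inequality. \qed

\section{Applications}\label{s9}

The indicator function of a box has Schwartz majorants and minorants with compactly supported Fourier transforms, arbitrarily close to it in $L^1$. The GUE correlation functions are bounded by $1$. Theorem \ref{main} therefore has the following consequence. Given a box in $\R^{k-1}$, $\eta>0$ and $A\ge28(k+1)$, if $n$ is large then for almost all $\pi$ the value of $R_k$ on the indicator of the box is within $\eta$ of its GUE value.

\subsection{Pair correlation; proof of Corollary \ref{cor} (1)}
The first assertion is the case $k=2$ of this consequence. For the second, note that the proportion of zeros which are not simple is at most $R_2(\pi;1_{\{0\}},H)$, and that the GUE value of this sum is $0$. \qed

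\subsection{Gaps; proof of Corollary \ref{cor} (2)}
Fix $s>0$. Let $p_\pi(s)$ be the proportion of $j$ for which some $j'\ne j$ has $0\le\tilde\gamma_{j'}-\tilde\gamma_j\le s$. Up to $o(1)$, it differs from the proportion of gaps of size at most $s$ by no more than the proportion of multiple zeros, which is small by (1).

By Bonferroni's inequalities, $p_\pi(s)$ lies between consecutive partial sums of
$$\sum_{l\ge1}\frac{(-1)^{l-1}}{l!}R_{l+1}(\pi;1_{[0,s]^l},H).$$
The corresponding GUE series has terms at most $s^l/l!$ in absolute value, and its sum is Gaudin's distribution function \cite{KS}. That function is continuous, so it suffices to treat finitely many $s$. For each of them finitely many $l$ suffice. These choices depend only on $\eta$, and they determine the largest $k$ that is needed. Take $A_0(\eta)=28(k+1)$ for this $k$. \qed

\section{Appendix}

We show that the measures $\sigma_W$ give enough mass to most cusp forms.

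\begin{prop}\label{weights}
Assume GRH and let $\eta>0$. For large $T$ there is a set $\cF^*\subset\cF_n(T)$ with $\#\cF^*\ge(1-\eta)\#\cF_n(T)$, and an admissible family of $O(n)$-invariant vectors $W_y$ with $\|W_y^\circ\|\asymp1$, indexed by a ball in $\R^{n-1}$, with the following property. For every $\pi\in\cF^*$, the mean over $y$ of $\sigma_{W_y}(\{\pi\})$ is $\gg1/\#\cF_n(T)$.
\end{prop}
\begin{proof}
Put $d=n-1+n(n-1)/2$. We use the following form of the theorem of Matz and Templier \cite{MT}. Let $\Omega$ be a bounded Weyl-invariant open set of tempered parameters, with piecewise smooth boundary. The number of forms with $\nu_\pi\in T\Omega$ is asymptotic to $c(\Omega)T^d$, where $c(\Omega)$ is proportional to $\int_\Omega\prod_{i<j}|\nu_i-\nu_j|\,d\nu$. The mean of $\s_\lambda\ol{\s_{\lambda'}}$ over these forms is its mean for the product of the $p$-adic Plancherel measures, up to $O(T^{-c}(|\lambda||\lambda'|)^{O_n(1)})$ for some $c>0$.

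Combining this with Weyl's law \cite{LV}, we have $\#\cF_n(T)\asymp T^d$. Moreover, all but a proportion $\eta/2$ of the forms are tempered at infinity and satisfy $|\nu_i-\nu_j|>c_\eta T$ for all $i\ne j$. We keep only these forms.

Next we bound $L(1,\pi,{\rm Ad})$, where $L(s,\pi,{\rm Ad})=L(s,\pi\times\tilde\pi)/\zeta(s)$. By GRH and the Borel--Carath\'eodory theorem, $\log L(s,\pi,{\rm Ad})\ll\log(T+|s|)$ for $\re s\ge\frac34$. Let $x=(\log T)^{10}$, and let $\omega$ be a smooth compactly supported cutoff equal to $1$ near $0$. Mellin inversion gives
$$\log L(1,\pi,{\rm Ad})=\sum_p\sum_{j\ge1}\frac{|\sum_i\alpha_{i,p}^j|^2-1}{jp^j}\,\omega(p^j/x)+o(1).$$
For the Plancherel measures, the inner sums are independent, are $O(1/p)$, and have mean $O(1/p^2)$. By the theorem just quoted, $\log L(1,\pi,{\rm Ad})$ has bounded mean square over our forms. After discarding a further proportion $\eta/2$ we have $L(1,\pi,{\rm Ad})\ll1$. This defines $\cF^*$.

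Let $\pi\in\cF^*$, and let $W_\pi$ be the $\ol\psi$-Whittaker function on $GL_n(\R)$ of its $L^2$-normalized spherical vector. For $b=\diag(b_1,\dots,b_{n-1},1)$ with $b_i>0$, put
$$h(b)=\delta(b)^{-1/2}(\det b)^{1/2}W_\pi(b).$$
Norms and gradients will be taken with respect to the variables $\log b_i$. We need three facts.

First, the residue of the Rankin--Selberg integral gives $\|h\|^2=c_n/L(1,\pi,{\rm Ad})\gg1$.

Second, by Stade's formula \cite{St}, $\int|h|^2(\det b)^{s-1}db$ is proportional, as a function of $s>0$, to $\prod_{i,j}\Gamma_\R(s+\nu_i-\nu_j)/\Gamma_\R(ns)$. Comparing $s=\frac12$ with $s=1$ and using $|\nu_i-\nu_j|\gg T$, we get
$$\int|h|^2\,(\det b/\det a_T)^{-1/2}\,db\ll\|h\|^2.$$

Third, the Casimir equation says that $\delta^{-1/2}W_\pi$ is an eigenfunction, with eigenvalue $\|\nu_\pi\|^2$, of the Toda operator $-\nabla^2+8\pi^2\sum_i(b_i/b_{i+1})^2$ on the Euclidean space $\R^n/\R(1,\dots,1)$. Integration by parts, justified with cutoffs since $h\in L^2$, gives
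$$\|\nabla h\|^2+8\pi^2\sum_i\int(b_i/b_{i+1})^2|h|^2\,db\ll T^2\|h\|^2.$$

By the last two bounds and Markov's inequality, at least half of $\|h\|^2$ comes from a region where all $b_i/b_{i+1}\ll T$ and $\det b\gg\det a_T$. In this region $a_T^{-1}b$ lies in a fixed compact set. Let $\omega_1\in C_c^\infty$ equal $1$ on that set, and put $h_1(b)=\omega_1(a_T^{-1}b)h(b)$. Then $\|h_1\|\gg1$ and $\|\nabla h_1\|\ll T\|h_1\|$. By Plancherel's theorem, for a large constant $B$,
$$\int_{|y|\le BT}\Big|\int h_1(b)\,b^{iy}\,db\Big|^2dy\gg1.$$

Fix $\omega_2\in C_c^\infty(\R_{>0})$ with $\int\omega_2(z)\,dz/z=1$. For $|y|\le BT$, $u\in N(\R)$, $z>0$ and $g_0\in O(n)$, define
$$W_y(uzbg_0)=\psi(u)\,\omega_2(z)\,\delta(b)^{1/2}\,\omega_1(a_T^{-1}b)\,\det(a_T^{-1}b)^{1/2}\,b^{iy}.$$
This family is admissible, and $\|W_y^\circ\|\asymp1$. Unfolding the Poincar\'e series gives
$$\sigma_{W_y}(\{\pi\})\asymp(\det a_T)^{-1}\Big|\int h_1(b)\,b^{iy}\,db\Big|^2.$$
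Its mean over $|y|\le BT$ is therefore $\gg T^{-(n-1)}(\det a_T)^{-1}=T^{-d}$.
\end{proof}

\end{document}
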